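\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.03in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\title{A quantitative form of L\^e's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f:(\C^2,0)\to(\C^3,0)$ be a finite, generically injective holomorphic germ of order $m\geq2$. We prove that, over a general plane passing near the origin, $f$ identifies at least $m^2/16$ pairs of distinct points and lowers the Euler characteristic by at least $\max\{m/2,m-4\}$. The first bound is optimal up to a constant factor, and the second is within $3$ of the optimum. In particular $f$ is not injective, which is L\^e's conjecture. We also prove a version in which the source is any normal surface germ. The proofs play a bound for the $\Upsilon$ invariant in the blown-up ball against the log discrepancies of a pencil adapted to the singular locus of the image.
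\end{abstract}

\section{Introduction}

\subsection*{L\^e's conjecture and the Double Point Theorem}

L\^e's conjecture predicts that a surface germ in $\C^3$ whose link is homeomorphic to $\Sph^3$ is an equisingular family of plane branches. An equivalent statement is that no injective holomorphic germ $(\C^2,0)\to(\C^3,0)$ has zero differential; see \cite{Bob}. The \emph{order} of a map germ is the least order of its coordinate functions, so the claim is that a germ of order $m\geq2$ identifies some points. Portilla Cuadrado \cite[Theorem~1.1]{Por} proved this for $m\geq5$. Here we drop the hypothesis of injectivity and ask how many points a germ of order $m$ must identify.

Let $f$ be finite and generically injective, with reduced image $X$, and let $\Sigma_1,\dots,\Sigma_c$ be the one-dimensional branches of $\operatorname{Sing}(X)$. Write $N_i$ for the multiplicity of $\Sigma_i$ at the origin and $r_i$ for the number of preimages of a point of $\Sigma_i\setminus\{0\}$. We define
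\[
 \rho(f)=\sum_{i=1}^cN_i(r_i-1),\qquad
 D(f)=\sum_{i=1}^cN_i\binom{r_i}{2}.
\]
If $H$ is a general plane passing near the origin, then $D(f)$ is the number of unordered pairs of distinct points of $f^{-1}(H)$ with the same image, and $\rho(f)=\chi(f^{-1}(H))-\chi(X\cap H)$. Points are counted without multiplicities. Each of the two numbers vanishes exactly when $f$ has an injective representative.

\begin{theorem}[Double Point Theorem]
\label{thm:main}
Let $f:(\C^2,0)\to(\C^3,0)$ be a finite, generically injective holomorphic germ of order $m\geq2$. Then
\[
 \rho(f)\geq\max\Bigl\{\frac m2,\ m-4\Bigr\}
 \qquad\text{and}\qquad
 D(f)\geq\frac{m^2}{16}.
\]
If $m\leq3$ or $m\equiv1\pmod{12}$, then $\rho(f)\geq m-1$. For every $m\geq2$ there is such a germ with $\rho(f)=m-1$ and $D(f)=\binom m2$.
\end{theorem}

An injective germ is finite and has $\rho(f)=0$, so the theorem contains L\^e's conjecture. The conjecture by itself gives only the lower bound $m/2$ for both invariants. We expect that $\rho(f)\geq m-1$ for every $m$, but we do not prove it. Remark~\ref{rem:remaining} describes the one configuration that we have not excluded.

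The examples with $\rho(f)=m-1$ have fibers with $m$ points. Our second result shows that large fibers are unavoidable if $\rho(f)$ is to grow only linearly with $m$.

\begin{theorem}
\label{thm:gap}
Let $f$ be as in Theorem~\ref{thm:main}, and suppose that the fibers of some representative have at most $R$ points. If $m>4R$, then $\rho(f)>m^2/24$. In all cases,
\[
 \rho(f)\geq\frac{m^3}{4R}-2m^2.
\]
\end{theorem}

For $R=1$ the first assertion is the Reduction Theorem of \cite{Por}.

The source need not be smooth either. Let $(S,0)$ be a normal surface germ with maximal ideal $\m$. The order of a germ $f:(S,0)\to(\C^3,0)$ is the largest $m$ such that its coordinate functions lie in $\m^m$, and $\rho(f)$ is defined as above. For an exceptional curve $E$ on a resolution of $S$, let $A(E)$ be its log discrepancy. Let $\kappa(S)$ be the least $\kappa\geq0$ such that $A(E)\geq-\kappa\ord_E(\m)$ for all such $E$. This number is finite, and it is zero exactly when $S$ is log canonical.

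\begin{theorem}
\label{thm:normal}
Let $(S,0)$ be a normal surface germ and let $f:(S,0)\to(\C^3,0)$ be finite and generically injective, of order $m\geq24\,\kappa(S)$. Then $\rho(f)\geq m-5$. In particular, an injective germ $(S,0)\to(\C^3,0)$ has order at most $\max\{5,24\,\kappa(S)\}$.
\end{theorem}

\subsection*{Earlier approaches}

N\'emethi \cite{Nem} approached the conjecture by comparing the vanishing cycles of a plane section of $X$ with those of its preimage. Keilen and Mond \cite{KM} showed that his argument has a gap. The conjecture was established for cyclic covers by Luengo and Pichon \cite{LP}, for images containing a smooth curve by Fern\'andez de Bobadilla \cite{Bob}, and for reflection maps by Pe\~nafort Sanchis \cite{Pen}.

The closest work is \cite{Por}, and our proof builds on it. From that paper we take the idea of turning a nearby plane section into a knot cobordism, evaluating $\Upsilon$ at $2$ divided by the largest transverse multiplicity, and comparing the outcome with the Riemann--Hurwitz formula. Floer invariants had been applied to deformations of plane branches and to cobordisms of algebraic knots in \cite{BL,Wan,FK}. It is announced in \cite{Por} that injective germs of orders $2$, $3$ and $4$ will be excluded in a separate article, by other methods. We have not seen that argument, and we claim no priority for the injective case.

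The double point scheme of a map germ is classical; see \cite{Mon}. It does not give lower bounds for $\rho(f)$ or $D(f)$ directly, because it may be nonreduced and may have components in the diagonal, corresponding to cuspidal edges of $X$.

\subsection*{Strategy and organization of the proof}

Let $d$ be the multiplicity of $X$. Choose a branch of $\operatorname{Sing}(X)$ along which the transverse multiplicity takes its largest value $a$. Let $N$ be the multiplicity of this branch, let $r$ be the number of preimages of a general point on it, and put $e=a-r$. Let $P$ be the number of critical points, with multiplicity, of a general linear form on $f^{-1}(H)$.

In Section~\ref{sec:polar} we prove
\[
 Ne\leq P\qquad\text{and}\qquad P+e\leq2d+\frac dN-\Theta .
\]
Here $N\Theta$ is a sum of log discrepancies attached to a pencil of curves on the source, and $\Theta>m+d/m$ when the source is smooth. The second inequality is the main new estimate. It is what gives access to the orders $2$, $3$ and $4$.

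In Section~\ref{sec:cobordism} we build a cobordism from the unknot to a connected sum of torus knots. Unlike the cobordism of \cite{Por}, it lies in the blown-up ball, and it allows singular points with several branches. In Section~\ref{sec:floer}, a theorem of Zemke \cite{Zem} turns it into the inequalities
\[
 P+\rho(f)\geq(j+1)d-1-\binom{j+1}{2}a\qquad\text{for }j\geq1 .
\]
The three theorems follow by eliminating $P$ and $e$.

\section{Plane sections and polar estimates}
\label{sec:polar}

From now on $(S,0)$ is a normal surface germ, possibly smooth, and $f:(S,0)\to(\C^3,0)$ is finite and generically injective, of order $m\geq2$. We abbreviate $\rho(f)$ to $\rho$. The map $f$ is the normalization of $X$ and is not an embedding, so $X$ is not normal. As $X$ is a hypersurface, $\Sigma=\operatorname{Sing}(X)$ is a curve.

For an irreducible curve germ $\Gamma$ and a function $h$, we write $i(h,\Gamma)$ for the order of $h$ on the normalization of $\Gamma$. We extend this notation to divisors by linearity.

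\subsection{Plane sections}

Put $d=\mult_0(X)$. Given linear coordinates $(t,y,z)$ on $\C^3$, let $v=t\circ f$ and $u=y\circ f$. We first require the following.
\begin{itemize}
\item[(G1)] The $z$-axis is not contained in the tangent cone of $X$.
\end{itemize}
Then $X$ is defined by a Weierstrass polynomial
\begin{equation}
 F=z^d+c_1(t,y)z^{d-1}+\dots+c_d(t,y),\qquad c_k\in(t,y)^k,
 \label{eq:weierstrass}
\end{equation}
and $(v,u):(S,0)\to(\C^2,0)$ is finite of degree $d$. Let $J$ be its ramification divisor, that is, the Weil divisor of zeros of $dv\wedge du$. Let $\Delta\subset\C^2$ be the image of $\operatorname{supp}(J)\cup f^{-1}(\Sigma)$ under $(v,u)$. A linear change of $(t,y)$ does not affect $J$, so we may also require the following.
\begin{itemize}
\item[(G2)] The line $\{t=0\}$ is not tangent to $\Delta$.
\end{itemize}
It follows that
\begin{equation}
 i(u,\Gamma)\geq i(v,\Gamma)\qquad\text{for every branch $\Gamma$ of $J$ or of $f^{-1}(\Sigma)$.}
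 \label{eq:transverse}
\end{equation}
Since $|z|=O(|t|+|y|)$ on $X$, we also have $i(t,\Sigma_i)=N_i$.

Fix a bidisk $\B=\{|y|\leq\epsilon,\ |z|\leq\epsilon'\}$ with $\epsilon\ll\epsilon'\ll1$. After rounding its corners we regard it as a smooth $4$-ball. For $|s|\ll\epsilon$ set
\[
 W_s=X\cap(\{s\}\times\B),\qquad V_s=f^{-1}(W_s),\qquad P=i(v,J).
\]
We view $W_s$ as a curve in $\B$. It meets $\partial\B$ transversely, in a link $\Lambda$ whose isotopy type does not depend on $s$.

\begin{proposition}
\label{prop:sections}
The germ $(W_0,0)$ is reduced, of multiplicity $d\geq m^2$. For small $s\neq0$ the following hold.
\begin{enumerate}
\item[(i)] The curve $V_s$ is smooth and connected, and $f:V_s\to W_s$ is the normalization.
\item[(ii)] The singular points of $W_s$ are its points on $\Sigma$. Exactly $N_i$ of them lie on $\Sigma_i$, and $W_s$ has $r_i$ branches at each of these. Moreover, $N_ir_i\geq m$.
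\item[(iii)] The number $\gamma=1-\chi(W_s)$ satisfies
\[
 \gamma=\mu(W_0,0)-\sum_{Q\in\operatorname{Sing}(W_s)}\mu(W_s,Q)=P-d+1+\rho .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Over a point outside $\Delta$ the polynomial $F$ has $d$ distinct roots and $(v,u)$ is unramified. By (G2), the curves $W_0$ and $V_0$ are therefore reduced. The multiplicity of $W_0$ is $d$ by \eqref{eq:weierstrass}. The degree $d$ is also the multiplicity of the ideal $(v,u)\subset\m^m$, so $d\geq m^2$.

The curve $V_s$ is the Milnor fiber of a smoothing of the reduced curve $V_0$, so it is connected \cite{BG}. The map $f:V_s\to W_s$ is finite and is biholomorphic away from $\Sigma$. This gives (i) and shows that $W_s$ is smooth away from $\Sigma$. It is singular on $\Sigma$, where $dF$ vanishes. Since $i(t,\Sigma_i)=N_i$, the branch $\Sigma_i$ meets $W_s$ in $N_i$ points. Each has $r_i$ preimages in $V_s$. Hence $N_ir_i=i(v,f^{-1}(\Sigma_i)_{\mathrm{red}})$, which is at least $m$ because $v\in\m^m$.

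Smoothing all the singular points of $W_s$ produces the Milnor fiber of $W_0$. Thus
$1-\mu(W_0,0)=\chi(W_s)-\sum_Q\mu(W_s,Q)$,
which is the first equality in (iii). The function $u$ presents $V_s$ as a branched cover of a disk, of degree $d$, and the zero divisor of $du|_{V_s}$ is cut out by $J$. So $\chi(V_s)=d-P$. Finally, $\chi(W_s)=\chi(V_s)-\rho$ by (ii).
\end{proof}

For small $s\neq0$, the multiplicity $a_i\geq2$ of $W_s$ at a point of $\Sigma_i$ depends only on $i$. Number the branches so that $a_1$ is largest, and put
\[
 a=a_1,\qquad N=N_1,\qquad r=r_1,\qquad e=a-r .
\]
We shall often use that
\begin{equation}
 Nr\geq m\qquad\text{and}\qquad\rho\geq N(r-1).
 \label{eq:basic}
\end{equation}

Let $J_1$ be the part of $J$ supported on $f^{-1}(\Sigma_1)$. The next lemma extends the count in \cite[Section~2.2]{Por} to singular points with several branches.

\begin{lemma}
\label{lem:ramification}
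We have $Ne\leq i(v,J_1)\leq P$.
\end{lemma}

\begin{proof}
If a point of $V_s$ corresponds to a branch of $W_s$ of multiplicity $k$, then $du|_{V_s}$ vanishes there to order at least $k-1$. At each of the $N$ points of $W_s\cap\Sigma_1$ there are $r$ branches, whose multiplicities add up to $a$. So at least $N(a-r)$ zeros of $du|_{V_s}$, counted with multiplicity, lie over $\Sigma_1$. The number of such zeros is $i(v,J_1)$.
\end{proof}

\subsection{A pencil adapted to the singular locus}

Subtracting a multiple of $t$ from $y$ preserves (G1), (G2), the divisor $J$ and all the numbers introduced so far. We may therefore assume that $i(y,\Sigma_1)\geq N+1$, the value $\infty$ being allowed. Then
\begin{equation}
 N\,i(u,\Gamma)\geq(N+1)\,i(v,\Gamma)\qquad\text{for every branch $\Gamma$ of $f^{-1}(\Sigma_1)$.}
 \label{eq:adapted}
\end{equation}

Let $\sigma:\widetilde S\to S$ be a resolution, biholomorphic over $S\setminus\{0\}$, on which $\m$ becomes invertible and $\psi=u^N/v^{N+1}$ becomes a holomorphic map to $\mathbb P^1$. For a divisor $Y$ on $S$ with strict transform $\widetilde Y$, let $\sigma^*Y$ be Mumford's pullback \cite{Mum}. This is the sum of $\widetilde Y$ and the exceptional $\mathbb Q$-divisor that makes it orthogonal to all exceptional curves. The log discrepancies are defined by
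\[
 K_{\widetilde S}=\sigma^*K_S+\sum_E(A(E)-1)E .
\]

Take a general $\lambda\in\C^*$, and let $G$ be the divisor of $g=u^N-\lambda v^{N+1}$. Near the exceptional set, $\widetilde G=\psi^{-1}(\lambda)$ is a disjoint union of smooth reduced disks. These cross exceptional curves $E_1,\dots,E_b$, listed with repetitions, one for each disk. At the corresponding point, $\psi$ restricts to a local coordinate on $E_\beta$. That point lies on no other exceptional curve, and not on the strict transforms of $J$ and $\{uv=0\}$. We define
\[
 \Theta=\frac1N\sum_{\beta=1}^bA(E_\beta).
\]
The curve $G$ covers the plane branch $\{y^N=\lambda t^{N+1}\}$ with degree $d$, and so
\begin{equation}
 \sum_\beta\ord_{E_\beta}(v)=i(v,G)=Nd,\qquad
 \sum_\beta\ord_{E_\beta}(u)=i(u,G)=(N+1)d .
 \label{eq:orders}
\end{equation}

\begin{proposition}
\label{prop:pencil}
We have
\[
 P+e\leq2d+\frac dN-\Theta .
\]
\end{proposition}

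\begin{proof}
The function $v$ vanishes on $E_\beta$, while $\psi$ is nonconstant on it. Hence the form
\[
 \frac{dv}{v}\wedge\frac{du}{u}=\frac1N\,\frac{dv}{v}\wedge\frac{d\psi}{\psi}
\]
has a pole of order exactly one along $E_\beta$. We compute $K_S$ and $K_{\widetilde S}$ with the form $dv\wedge du$, so that $K_S=J$, and obtain
\[
 A(E_\beta)=\ord_{E_\beta}(uv)-\ord_{E_\beta}(\sigma^*J).
\]
Summing over $\beta$ and using \eqref{eq:orders} gives $N\Theta=(2N+1)d-\widetilde G\cdot\sigma^*J$. By the symmetry of the intersection pairing,
$\widetilde G\cdot\sigma^*J=\sigma^*G\cdot\widetilde J=i(g,J)$. Therefore
\begin{equation}
 N\Theta=(2N+1)d-i(g,J).
 \label{eq:adjunction}
\end{equation}
For every branch $\Gamma$ of $J$ we have $i(g,\Gamma)\geq N\,i(v,\Gamma)$ by \eqref{eq:transverse}. For the branches of $J_1$ we have $i(g,\Gamma)\geq(N+1)\,i(v,\Gamma)$ by \eqref{eq:adapted}. With Lemma~\ref{lem:ramification} this gives
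\[
 i(g,J)\geq NP+i(v,J_1)\geq N(P+e).
\]
Substituting in \eqref{eq:adjunction} and dividing by $N$ finishes the proof.
\end{proof}

\subsection{Lower bounds for log discrepancies}

We first check that $\kappa(S)$ is finite. Take a resolution with simple normal crossings on which $\m$ is invertible, and choose $\kappa\geq0$ so that $A(E)+\kappa\ord_E(\m)\geq0$ for its finitely many exceptional curves. When we blow up a crossing, the value of this expression on the new curve is the sum of its two previous values. When we blow up any other exceptional point, it is the previous value plus one. So the inequality persists on all further blowups.

On a smooth surface there is a much better bound. It is a known form of Izumi's inequality, and amounts to the comparison of thinness and skewness in \cite[Chapter~3]{FJ}. We include a proof.

\begin{lemma}
\label{lem:izumi}
Let $E$ be an exceptional curve over $(\C^2,0)$, and let $h\in\m$ have order $k$. Then
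\[
 A(E)\geq\ord_E(\m)+\frac{\ord_E(h)}{k}.
\]
\end{lemma}

\begin{proof}
In general coordinates $(x_1,x_2)$, the function $h$ is a unit times $\prod_{j=1}^k(x_1-\alpha_j(x_2))$, where the $\alpha_j$ are Puiseux series. Near a general point of $E$, choose coordinates $(\xi,\eta)$ with $E=\{\xi=0\}$ and $x_2=\xi^n$. Note that $n\geq\ord_E(\m)$. Let $l$ be the order in $\xi$ of $\partial x_1/\partial\eta$. From
\[
 dx_1\wedge dx_2=n\xi^{n-1}\frac{\partial x_1}{\partial\eta}\,d\eta\wedge d\xi
\]
we read off $A(E)=n+l$. Each factor $x_1-\alpha_j(\xi^n)$ is a Puiseux series in $\xi$ with coefficients holomorphic in $\eta$. Its derivative with respect to $\eta$ is $\partial x_1/\partial\eta$, so its order in $\xi$ is at most $l$. Thus $\ord_E(h)\leq kl$.
\end{proof}

\begin{proposition}
\label{prop:theta}
We have $\Theta\geq-\kappa(S)\,d/m$. If $S$ is smooth, then
\[
 \Theta>m+\frac dm\geq2m .
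\]
\end{proposition}

\begin{proof}
Since $v\in\m^m$, we have $\ord_{E_\beta}(\m)\leq\ord_{E_\beta}(v)/m$. The first claim now follows from \eqref{eq:orders} and the definition of $\kappa(S)$.

Let $S$ be smooth. Then $\sum_\beta\ord_{E_\beta}(\m)=\mult_0(G)=\ord_0(g)\geq Nm$. By \eqref{eq:weierstrass}, the order of $z\circ f$ is at least the smaller of the orders of $u$ and $v$, so one of $u$ and $v$ has order $m$. If $u$ has order $m$, we apply Lemma~\ref{lem:izumi} to $h=u$ and sum over $\beta$. This gives
\[
 N\Theta\geq Nm+(N+1)\frac dm .
\]
Otherwise $v$ has order $m$ and $\ord_0(g)>Nm$, and the choice $h=v$ gives $N\Theta>Nm+Nd/m$. In both cases $\Theta>m+d/m$. The last inequality holds because $d\geq m^2$.
\end{proof}

\section{A knot cobordism in the blown-up ball}
\label{sec:cobordism}

All links and cobordisms below are smooth and oriented, and $g_3$ denotes the Seifert genus. Fix a small $s\neq0$. For a singular point $Q$ of $W_s$, let $L_Q$, $\mu_Q$ and $a_Q$ be the link, the Milnor number and the multiplicity of $(W_s,Q)$. We construct three cobordisms,
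\[
 \text{unknot}\ \longrightarrow\ \Lambda\ \longrightarrow\ L\ \longrightarrow\ K,
\]
where $L$ is a connected sum of the links $L_Q$ and $K$ is a connected sum of torus knots.

\subsection{The cap}

Let $\widetilde\B$ be the blowup of $\B$ at the origin, and let $E_0$ be its exceptional curve.

\begin{lemma}
\label{lem:cap}
The link $\Lambda$ bounds a properly embedded surface $C\subset\widetilde\B$ without closed components such that
\[
 C\cdot E_0=d\qquad\text{and}\qquad\chi(C)=1-\mu(W_0,0)+d(d-1).
\]
\end{lemma}

\begin{proof}
Add to $F(0,y,z)$ a small general homogeneous form of degree $d$, and let $W'\subset\B$ be the zero set of the sum. Its boundary is isotopic to $\Lambda$, and it has an ordinary $d$-fold point at the origin. It is smooth elsewhere by Sard's theorem, since the forms of degree $d$ have no other common zero. Smoothing the $d$-fold point produces the Milnor fiber of $W_0$, so
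\[
 \chi(W')=1-\mu(W_0,0)+(d-1)^2 .
\]
Let $C$ be the strict transform of $W'$. It is smooth and meets $E_0$ transversely in $d$ points, so $\chi(C)=\chi(W')+d-1$. It has no closed component because $\B$ contains no compact curve without boundary.
\end{proof}

\subsection{The exterior of the singular points}

The next construction is that of \cite[Section~3.2]{Por}, where all the $L_Q$ are knots. In our setting it ends at a link.

\begin{lemma}
\label{lem:exterior}
There is a connected cobordism in $\Sph^3\times[0,1]$, of Euler characteristic $-\gamma$, from $\Lambda$ to a connected sum $L$ of the links $L_Q$.
\end{lemma}

\begin{proof}
Choose disjoint Milnor balls $\B_Q\subset\B$ around the singular points. Their preimages in $V_s$ are disjoint disks, one for each branch. Select one disk over each $Q$. Since $V_s$ is connected, we can join the selected disks by disjoint arcs, in the pattern of a tree, whose interiors avoid all the disks. Thicken the images of the arcs to $1$-handles in $\B$, each meeting $W_s$ in a band. The union of these handles and the balls $\B_Q$ is, after rounding corners, a smooth ball $\B'$ in the interior of $\B$. The link $L=W_s\cap\partial\B'$ is the connected sum of the $L_Q$ along the selected components.

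The complement of the interior of $\B'$ in $\B$ is diffeomorphic to $\Sph^3\times[0,1]$, and it meets $W_s$ in a cobordism from $L$ to $\Lambda$. The set $W_s\cap\B'$ is a tree of cones and bands, so it is contractible. Hence this cobordism has Euler characteristic $\chi(W_s)-1=-\gamma$. The preimage of $W_s\cap\B'$ in $V_s$ is a disjoint union of disks, so its complement is connected. Reversing the interval and the orientation of the surface gives a cobordism from $\Lambda$ to $L$.
\end{proof}

\subsection{Braids and the composite cobordism}

\begin{lemma}
\label{lem:braid}
There are positive torus knots $T_Q=T(a_Q,q_Q)$ with $q_Q>a_Q$ such that $K=\mathop{\#}_QT_Q$ is obtained from $L$ by $2g_3(K)-\sum_Q\mu_Q$ oriented band attachments.
\end{lemma}

\begin{proof}
The link $L_Q$ is the closure of a positive braid word on $a_Q$ strands, of length $\ell_Q=\mu_Q+a_Q-1$; see \cite[Section~8.3]{BK} and the account in \cite[Section~3.1]{Por}. Choose $q_Q>\max\{\ell_Q,a_Q\}$ coprime to $a_Q$. Our word is a subword of the $q_Q$-th power of the product of all the Artin generators in increasing order, because we may take one letter from each of the first $\ell_Q$ factors. The closure of that power is $T_Q$. Inserting a letter is an oriented band attachment, and the number of missing letters is
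\[
 (a_Q-1)q_Q-\ell_Q=2g_3(T_Q)-\mu_Q .
\]
In each summand, the bands can be placed away from the small balls used to form the connected sum. Attaching all of them turns $L$ into $K$. The count follows from the additivity of $g_3$.
\end{proof}

\begin{corollary}
\label{cor:cobordism}
There is a connected knot cobordism $(Z,M)$ from the unknot in $\Sph^3$ to $K$ with the following properties. The manifold $Z$ is $\widetilde\B$ with an open ball removed, the class $[M]$ is $d$ times a generator of $H_2(Z,\partial Z;\mathbb Z)\cong H_2(Z;\mathbb Z)$, and
\[
 g(M)=g_3(K)+\gamma-\frac{d(d-1)}2 .
\]
\end{corollary}

\begin{proof}
Remove from $\widetilde\B$ a small ball centered at an interior point of $C\setminus E_0$. What remains of $C$ is a cobordism from the unknot to $\Lambda$. Compose it with the cobordism of Lemma~\ref{lem:exterior}, and then with the trace of the band attachments of Lemma~\ref{lem:braid}. This only adds a collar to the ambient manifold. The middle piece is connected and meets every component of the other two, so the resulting surface $M$ is connected. Its class is determined by $M\cdot E_0=d$. By Proposition~\ref{prop:sections}(iii),
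\begin{align*}
 \chi(M)&=\bigl(d(d-1)-\mu(W_0,0)\bigr)-\gamma+\Bigl(\sum_Q\mu_Q-2g_3(K)\Bigr)\\
 &=d(d-1)-2\gamma-2g_3(K).
\end{align*}
Since $M$ has two boundary components, $\chi(M)=-2g(M)$.
\end{proof}

\section{Knot Floer inequalities and proofs of the theorems}
\label{sec:floer}

\subsection{The \texorpdfstring{$\Upsilon$}{Upsilon} invariant in a negative definite cobordism}

Let $\Upsilon_K:[0,2]\to\mathbb R$ be the invariant of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}. We use three facts about it.
\begin{itemize}
\item[(U1)] It vanishes for the unknot and is additive under connected sum \cite[Proposition~1.8]{OSS}.
\item[(U2)] If $T$ is the knot of a plane branch of multiplicity $k\geq2$, then $\Upsilon_T(\tau)=-g_3(T)\tau$ for $0\leq\tau\leq2/k$. This is due to Wang \cite[Theorem~5 of the arXiv version]{Wan}.
\item[(U3)] Let $(Z,M)$ be a connected oriented knot cobordism from $(\Sph^3,K_1)$ to $(\Sph^3,K_2)$, with $b_1(Z)=b_2^+(Z)=0$. For every characteristic vector $w$ of the intersection form of $Z$ and every $\tau\in[0,1]$,
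\[
 \Upsilon_{K_2}(\tau)\geq\Upsilon_{K_1}(\tau)
 +\frac{w^2+b_2(Z)-2\tau\langle w,[M]\rangle+2\tau[M]^2}{4}-g(M)\tau .
\]
This is due to Zemke \cite[Theorem~1.1]{Zem}.
\end{itemize}

\begin{proposition}
\label{prop:floer}
For every integer $j\geq1$ we have $\gamma\geq jd-\binom{j+1}{2}a$. Equivalently,
\begin{equation}
 P+\rho\geq(j+1)d-1-\binom{j+1}{2}a .
 \label{eq:floer}
\end{equation}
\end{proposition}

\begin{proof}
Put $\tau=2/a\in(0,1]$. Each $T_Q$ is the knot of a plane branch of multiplicity $a_Q\leq a$. By (U1) and (U2), $\Upsilon_K(\tau)=-g_3(K)\tau$.

The manifold $Z$ of Corollary~\ref{cor:cobordism} is simply connected with intersection form $(-1)$, and $[M]^2=-d^2$. Let $w$ be $2j+1$ times a generator, with the sign for which $\langle w,[M]\rangle=-(2j+1)d$. Then (U3) reads
\[
 -g_3(K)\tau\geq-j(j+1)+jd\tau-\frac{d(d-1)}2\,\tau-g(M)\tau .
\]
Substituting the value of $g(M)$ leaves $\gamma\tau\geq jd\tau-j(j+1)$, and we divide by $\tau$. The second form follows from Proposition~\ref{prop:sections}(iii).
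\end{proof}

\subsection{Numerical estimates}

\begin{proposition}
\label{prop:estimates}
We have
\begin{align}
 \rho+r+1&\geq\Theta-\frac dN,
 \label{eq:first}\\
 \rho+3r+1&\geq\Bigl(1-\frac3N-\frac2{N+1}\Bigr)d+\frac{N+3}{N+1}\,\Theta .
 \label{eq:second}
\end{align}
\end{proposition}

\begin{proof}
Recall that $a=e+r$. For $j=1$, inequality \eqref{eq:floer} says that $\rho+r+1\geq2d-(P+e)$. Proposition~\ref{prop:pencil} turns this into \eqref{eq:first}.

Lemma~\ref{lem:ramification} gives $(N+1)e\leq P+e$. So for $j=2$, inequality \eqref{eq:floer} yields
\[
 \rho+3r+1\geq3d-(P+e)-2e\geq3d-\frac{N+3}{N+1}(P+e).
\]
We apply Proposition~\ref{prop:pencil} again. Inequality \eqref{eq:second} follows from the identity
\[
 3-\frac{(N+3)(2N+1)}{N(N+1)}=1-\frac3N-\frac2{N+1}. \qedhere
\]
\end{proof}

The coefficient of $d$ in \eqref{eq:second} increases with $N$. It equals $1/15$ for $N=5$ and $3/14$ for $N=6$.

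\begin{corollary}
\label{cor:cases}
Suppose that $S$ is smooth.
\begin{enumerate}
\item[(i)] If $r=1$, then $\rho\geq m-1$.
\item[(ii)] If $N\geq5$, then
\begin{equation}
 \rho+3r+1>\frac{m^2}{15}+2m
 \qquad\text{and}\qquad
 \rho>\frac{m^2}{24}+\frac54(m-2).
 \label{eq:large}
\end{equation}
In particular $\rho\geq m-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $r=1$, then $N\geq m$ by \eqref{eq:basic}. Inequality \eqref{eq:first} and Proposition~\ref{prop:theta} give
\[
 \rho+2>m+\frac dm-\frac dN\geq m .
\]
As $\rho$ is an integer, this proves (i).

Let $N\geq5$. The first inequality in \eqref{eq:large} follows from \eqref{eq:second}, since $d\geq m^2$ and $\Theta>2m$. By \eqref{eq:basic} we have $r\leq1+\rho/5$, so its left side is at most $\frac85\rho+4$. This gives the second inequality.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
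We start with $\rho$. By Corollary~\ref{cor:cases}, we have $\rho\geq m-1$ unless $r\geq2$ and $N\leq4$. In that remaining case, \eqref{eq:basic} gives
\[
 \rho\geq\frac{Nr}2\geq\frac m2
 \qquad\text{and}\qquad
 \rho\geq Nr-N\geq m-4 .
\]
For $m\leq3$ the first of these already implies $\rho\geq m-1$. If $m\equiv1\pmod{12}$, then $N$ divides $m-1$. Since $Nr>m-1$, we get $Nr\geq m-1+N$, and again $\rho\geq m-1$.

We turn to $D(f)$. The identity $\binom{r_i}{2}=(r_i-1)+\binom{r_i-1}{2}$ shows that
\[
 D(f)\geq\rho+N\binom{r-1}{2}.
\]
In particular $D(f)\geq1$, which settles $m\leq4$. Let $m\geq5$. If $N\leq4$, then $r\geq m/4>1$, and so
\[
 D(f)\geq\frac{Nr}{2}(r-1)\geq\frac m2\cdot\frac r2\geq\frac{m^2}{16}.
\]
If $N\geq5$, we use that $5\binom{r-1}{2}\geq3r-6$ for all integers $r\geq1$. Together with \eqref{eq:large}, this gives
\[
 D(f)\geq\rho+3r-6>\frac{m^2}{15}+2m-7>\frac{m^2}{16}.
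\]

Finally, consider the finite germ of order $m$ given by
\[
 f(x_1,x_2)=\bigl(x_1^m,\ x_2^m,\ x_2^{m+1}(1+x_1)\bigr).
\]
Suppose that $f(x_1,x_2)=f(x_1',x_2')$ with $x_2\neq0$. Then $x_2'=\zeta x_2$ with $\zeta^m=1$, and the third coordinate gives $\zeta=(1+x_1)/(1+x_1')$. Near the origin this forces $\zeta=1$, and hence $x_1'=x_1$. So $f$ is injective off the line $\{x_2=0\}$. This line is the full preimage of the first coordinate axis, which it covers with degree $m$. Thus $\rho(f)=m-1$ and $D(f)=\binom m2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We have $r\leq R$. If $m>4R$, then $N\geq5$ by \eqref{eq:basic}, and $\rho>m^2/24$ by \eqref{eq:large}.

The second assertion is trivial for $m\leq8R$, so assume $m>8R$. Put $n=m/r$, so that $8<n\leq N$. By Propositions~\ref{prop:pencil} and~\ref{prop:theta},
\begin{equation}
 P+e\leq2d+\frac dn-2m .
 \label{eq:polar-n}
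\end{equation}
Lemma~\ref{lem:ramification} gives $(n+1)e\leq P+e$, and $(n+1)r=m+r\leq2m$. Adding these, we get $(n+1)a\leq2d+d/n$, and hence $a\leq2d/n$. We insert this bound and \eqref{eq:polar-n} in \eqref{eq:floer} to obtain
\[
 \rho\geq d\Bigl(j-\frac{j(j+1)}n-1-\frac1n\Bigr).
\]
Take $j=\lfloor n/2\rfloor$. Then $|2j+1-n|\leq1$, so
\[
 j-\frac{j(j+1)}n=\frac{(n-1)^2-(2j+1-n)^2}{4n}\geq\frac{n-2}4 .
\]
It follows that $\rho\geq d(n/4-2)\geq m^2\bigl(m/(4R)-2\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
There is nothing to prove if $m=1$, so let $m\geq2$. If $N\leq5$, then $\rho\geq Nr-N\geq m-5$ by \eqref{eq:basic}. Let $N\geq6$. Then $r\leq1+\rho/6$ and $(N+3)/(N+1)\leq9/7$. Proposition~\ref{prop:theta} and the hypothesis on $m$ give $\Theta\geq-d/24$. So \eqref{eq:second} yields
\[
 \frac32\rho+4\geq\Bigl(\frac3{14}-\frac97\cdot\frac1{24}\Bigr)d=\frac{9d}{56}\geq\frac{9m^2}{56}.
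\]
Therefore
\[
 \rho\geq\frac{3m^2}{28}-\frac83=m-5+\frac3{28}\Bigl(m-\frac{14}3\Bigr)^2\geq m-5 .
\]
An injective germ has $\rho=0$, which gives the last assertion.
\end{proof}

\begin{remark}
\label{rem:remaining}
Suppose that $S$ is smooth and $\rho\leq m-2$. Each $\Sigma_i$ with $r_i\geq2$ contributes at least $N_ir_i/2$ to $\rho$, and $N_ir_i$ is at least $m$ times the multiplicity of the reduced curve $f^{-1}(\Sigma_i)$. So there is only one such branch, and its preimage is smooth. By Corollary~\ref{cor:cases} and \eqref{eq:basic}, this branch is $\Sigma_1$, and
\[
 N\in\{2,3,4\},\qquad m\leq Nr\leq m+N-2 .
\]
Thus $f$ would be injective off a smooth curve, and would map that curve with degree $r\geq2$ onto a branch of multiplicity $2$, $3$ or $4$. We know no such germ. Excluding them would prove that the least value of $\rho(f)$ is $m-1$ in every order.
\end{remark}

\begin{thebibliography}{Mum61}

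\bibitem[BL16]{BL}
M.~Borodzik and C.~Livingston,
\emph{Semigroups, $d$-invariants and deformations of cuspidal singular points of plane curves},
J. Lond. Math. Soc. (2) 93 (2016); arXiv:1305.2868.

\bibitem[BK86]{BK}
E.~Brieskorn and H.~Kn\"orrer,
\emph{Plane Algebraic Curves}, Birkh\"auser, 1986.

\bibitem[BG80]{BG}
R.-O.~Buchweitz and G.-M.~Greuel,
\emph{The Milnor number and deformations of complex curve singularities},
Invent. Math. 58 (1980), 241--281.

\bibitem[FJ04]{FJ}
C.~Favre and M.~Jonsson,
\emph{The Valuative Tree}, Lecture Notes in Math. 1853, Springer, 2004.

\bibitem[FK17]{FK}
P.~Feller and D.~Krcatovich,
\emph{On cobordisms between knots, braid index, and the Upsilon-invariant},
Math. Ann. 369 (2017); arXiv:1602.02637.

\bibitem[Fer06]{Bob}
J.~Fern\'andez de Bobadilla,
\emph{A reformulation of L\^e's conjecture},
Indag. Math. (N.S.) 17 (2006), 345--352.

\bibitem[KM04]{KM}
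T.~Keilen and D.~Mond,
\emph{Injective analytic maps -- a counterexample to the proof},
arXiv:math/0409426.

\bibitem[LP05]{LP}
I.~Luengo and A.~Pichon,
\emph{L\^e's conjecture for cyclic covers},
in Singularit\'es Franco-Japonaises, S\'emin. Congr. 10, Soc. Math. France, 2005.

\bibitem[Mon87]{Mon}
D.~Mond,
\emph{Some remarks on the geometry and classification of germs of maps from surfaces to 3-space},
Topology 26 (1987), 361--383.

\bibitem[Mum61]{Mum}
D.~Mumford,
\emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity},
Publ. Math. IH\'ES 9 (1961), 5--22.

\bibitem[N\'em93]{Nem}
A.~N\'emethi,
\emph{Injective analytic maps},
Duke Math. J. 69 (1993).

\bibitem[OSS17]{OSS}
P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o,
\emph{Concordance homomorphisms from knot Floer homology},
Adv. Math. 315 (2017); arXiv:1407.1795.

\bibitem[Pe\~n20]{Pen}
G.~Pe\~nafort Sanchis,
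\emph{Reflection maps},
Math. Ann. 378 (2020); arXiv:1609.03222.

\bibitem[Por26]{Por}
P.~Portilla Cuadrado,
\emph{A reduction theorem for L\^e's conjecture},
arXiv:2610.10418.

\bibitem[Wan16]{Wan}
S.~Wang,
\emph{On the first singularity for the Upsilon invariant of algebraic knots},
Bull. Lond. Math. Soc. 48 (2016); arXiv:1505.06835.

\bibitem[Zem19]{Zem}
I.~Zemke,
\emph{Link cobordisms and absolute gradings on link Floer homology},
Quantum Topol. 10 (2019); arXiv:1701.03454.

\end{thebibliography}

\end{document}
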